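\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem*{MTheorem}{Main Theorem}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Definition}[Theorem]{Definition}

\def\C{\mathbb{C}}
\def\R{\mathbb{R}}
\def\cP{\mathcal{P}}
\def\cE{\mathcal{E}}
\def\fa{\mathfrak{a}}
\def\fb{\mathfrak{b}}
\def\NElem{\mathrm{NElem}}
\def\inv{\mathrm{inv}}

\begin{document}
\title[Resolution of Differential Operators]{Resolution of Singularities of Differential Operators in Dimension Three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that an analytic linear differential operator of any order on a three-dimensional manifold becomes elementary, that is, log canonical, after finitely many weighted blowing-ups with centers over its nonelementary points. The same holds for systems of operators, for polydifferential operators and for all tensor fields. In this generality the statement is false in every dimension greater than three.
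\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
\subsection{Main Result}
Let $M$ be a connected complex manifold. A \emph{polydifferential operator} in $q\ge0$ arguments, of order at most $d$, is written in local coordinates as
$$
P(f_1,\dots,f_q)=\sum_{|\beta_1|+\dots+|\beta_q|\le d}a_\beta\,\partial^{\beta_1}f_1\cdots\partial^{\beta_q}f_q
$$
with holomorphic coefficients $a_\beta$. For $q=1$ this is a linear differential operator. A contravariant tensor is an operator which is a derivation in each argument. A \emph{system} $\cP$ is a nonzero coherent $\mathcal O_M$-module of operators, with $q$ and $d$ fixed.

Let $\pi$ be a smooth proper modification of an open subset of $M$, and let $D=\{t=0\}$ be a prime divisor on it. The \emph{multiplicity} $\nu_D(P)$ is the largest integer $m$ such that, at a general point of $D$, the operator $t^{-m}\pi^*P$ can be expressed with holomorphic coefficients in terms of vector fields tangent to $D$. For a system we take the minimum over a set of generators.

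\begin{Definition}
The system $\cP$ is \emph{elementary} at $p$ if $\nu_D(\cP)\le0$ for every such divisor $D$ whose image contains $p$. The set of the other points is denoted by $\NElem(\cP)$.
\end{Definition}

A vector field is elementary in this sense exactly when it is nonsingular or has a non-nilpotent linear part \cite{MP}. For a foliation, the condition is log canonicity. In general it implies that, in every coordinate system at $p$, the origin belongs to the Newton polyhedron of $\cP$. No choice of weights can then give positive weight to all its monomials.

The \emph{strict transform} of $\cP$ under a blowing-up with exceptional divisor $D=\{t=0\}$ is $t^{-\nu_D(\cP)}\pi^*\cP$. Weighted blowing-ups are understood in the category of smooth orbifolds.

\begin{MTheorem}
Let $\cP$ be a system on a three-dimensional complex manifold $M$. Then $\NElem(\cP)$ is a nowhere dense closed analytic set. Each compact set $K\subset M$ has a neighborhood $M_0$ with a finite sequence of weighted blowing-ups
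$$
M_0\longleftarrow M_1\longleftarrow\cdots\longleftarrow M_n
$$
such that
\begin{itemize}
\item[(i)] the centers are smooth and lie over $\NElem(\cP)$;
\item[(ii)] the preimage of $\NElem(\cP)$ in $M_n$ is a divisor with normal crossings;
\item[(iii)] the strict transform of $\cP$ is elementary at every point of $M_n$.
\end{itemize}
If $\cP$ is the complexification of a real analytic system, the centers are invariant under conjugation.
\end{MTheorem}

Since $\Omega^1\cong\Lambda^2T\otimes\Lambda^3\Omega^1$, every nonzero tensor field on a threefold generates a system. So the theorem applies to linear partial differential equations of any order, to Pfaff equations (integrable or not), and to webs, Poisson structures and conformal structures. The restriction on the dimension cannot be removed.

\begin{Theorem}\label{thm-four}
For each $n\ge4$ there is a polynomial polydifferential operator $P$ on $\C^n$ with the following property. Let $\pi$ be a proper bimeromorphic map from a smooth orbifold to a neighborhood of $0$ which is an isomorphism outside $\NElem(P)$. Then $\pi^*P$, divided by the greatest common divisor of its coefficients, has a nonelementary point.
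\end{Theorem}

\subsection{Previous Works}
Planar vector fields were resolved by Seidenberg \cite{Se}. In dimension three, the problem was solved by Panazzolo \cite{P} for real analytic vector fields, and by McQuillan and Panazzolo \cite{MP} for complex foliations by curves. Related birational results are in \cite{CRS}. Cano \cite{C} treated integrable one-forms in dimension three, with finer final models than ours. Elementary models of foliations by curves in arbitrary dimension have appeared very recently; see \cite[\S3]{GHX}. The papers \cite{ABTW,BS} prove relative resolution theorems for foliations, and \cite{LMPZ} reduces the singularities of subvarieties of Poisson threefolds.

We recall that Panazzolo has proposed in lectures the extension of the problem to differential operators, with final models defined by the Newton polyhedron, and has announced a solution in dimension two. We have not consulted a written account, and we use nothing from it. We know of no earlier resolution theorem for general operators of order greater than one in dimension three.

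Several of our tools are borrowed. The invariant $k$ below is a relative of the virtual height of \cite{P}. The choice of extremal weights follows \cite{K,ATW2,Mc}. Subsection~\ref{sub-corner} adapts Hironaka's characteristic polygon \cite{H}. The idea of testing log canonicity by reaching a divisor through controlled blowing-ups is also used in \cite{BS}.

\subsection{Overview of the Paper}
We first make the bad points lie on a divisor $E$, and restrict the system to $E$. At a smooth point of $E$ this gives operators in two variables. Among all formal coordinates $(x,y)$ and all weights $(s,1)$ with $0\le s\le1$, we maximize the multiplicity $k$ and then minimize $s$. The pair $(k,s)$ is our invariant (section~\ref{sec-inv}).

The main difficulty is to show that it decreases. The Newton polygon of an operator contains points with negative coordinates, so a change $y\mapsto y+\varphi(x)$ can improve it in ways that are impossible for a function. We have no substitute for maximal contact. Instead we compactify the exceptional plane and use a dichotomy on the resulting rational surface (Appendix~\ref{app}). Either its logarithmic tangent sheaf has no subsheaf of positive slope, and this bounds the multiplicity of all operators at once. Or its anticanonical class is big, and then a finitely generated degeneration is available. Section~\ref{sec-local} deduces the local resolution from this.

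The process stops when no monomial valuation on a stratum of $E$ gives positive multiplicity. In section~\ref{sec-global} we show that no divisor at all does so. For this we run the same algorithm on the product of $\cP$ with a slowly increasing power of an ideal.

\subsection{An Example}
We prove Theorem~\ref{thm-four}. Take coordinates $(x,y_1,y_2,y_3)$ on $\C^4$; for $n>4$ add unused variables. Let $Q=y_1^2+y_2^2+y_3^2$, let $J=\partial_{y_1}\wedge\partial_{y_2}\wedge\partial_{y_3}$, and put
$$
P(f_1,\dots,f_6)=Q^3\,J(f_1,f_2,f_3)\,J(f_4,f_5,f_6)+x\,f_1\cdots f_6 .
$$
It is elementary on $\{x\neq0\}$, where $P(1,\dots,1)$ is a unit. So $\pi$ is an isomorphism over this set. Let $\Gamma$ be the lift of the punctured axis $\{y=0,\ x\ne0\}$. We work in a chart at a limit point $p$ of $\Gamma$ over $x=0$.

Let $e$ be a reduced equation of $\{x=0\}$ at $p$. Let $\vartheta$ be the trivector obtained by contracting $e\,dx/x$ with the dual of a volume form of the chart. It is holomorphic, and nonzero at the general point of each component of $\{e=0\}$. Write $Q=Bh$ and $J=j\vartheta$, where $B$ and $j$ have zeros and poles only on $\{e=0\}$, and $h$ is prime to $e$. Then
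$$
\pi^*P=A\,h^3\,\vartheta\otimes\vartheta+x,\qquad A=B^3j^2 .
$$
If $g$ is the greatest common divisor of the coefficients, both $A/g$ and $x/g$ are holomorphic.

Along $\Gamma$ the function $h$ is singular and $\mathrm{Hess}\,Q=B\,\mathrm{Hess}\,h$. The contraction of $J\otimes J$ with three copies of $\mathrm{Hess}\,Q$ is a nonzero constant. On $\Gamma$ this constant equals $A$ times the contraction of $\vartheta\otimes\vartheta$ with three copies of $\mathrm{Hess}\,h$, which is bounded. So $A$ does not tend to zero along $\Gamma$. It follows that $x/g$ is not a unit, for otherwise $x$ would divide $A$.

Hence $\{h=x/g=0\}$ has a component $W$ of codimension two. Blow up $W$ near a smooth point. Along the exceptional divisor, $e$, $h$ and $x/g$ have multiplicity at least $1$, the form $dx/x$ is logarithmic, and the dual volume form has multiplicity $-2$. So $\vartheta$ has multiplicity at least $-1$. Therefore $\pi^*P/g$ has multiplicity at least $\min(3-2,1)=1$, and is not elementary. \qed

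\subsection{Notations}
A \emph{valuation} is a positive rational multiple of some $\nu_D$. It is \emph{centered at $p$} if the image of $D$ is $\{p\}$. Global objects are germs along a compact set. Local statements on an orbifold are made in a chart. The letter $d\geq1$ always denotes a bound for the order.

\section{Multiplicities and Blowing-up}
\subsection{Test Functions and Supports}
Call $g_1,\dots,g_n$ a \emph{test system} for $\nu=\nu_D$ if the forms $dg_i/g_i$ are a basis of the logarithmic forms at the general point of $D$. For polynomials, this means that their initial forms are algebraically independent.

\begin{Lemma}\label{lem-test}
We have $\nu(P(f_1,\dots,f_q))\ge\nu(P)+\sum\nu(f_i)$. Equality holds for some monomials $f_i$ in any given test system.
\end{Lemma}
\begin{proof}
Logarithmic vector fields do not decrease $\nu$, which gives the inequality. Write $P=\sum a_\gamma\theta^{\gamma_1}\otimes\dots\otimes\theta^{\gamma_q}$ in the frame $\theta$ dual to the $dg_i/g_i$. Then $\nu(P)=\min\nu(a_\gamma)$, and
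$$P(g^{m_1},\dots,g^{m_q})=g^{m_1+\dots+m_q}\sum a_\gamma m^\gamma .$$
The values of the last polynomial in $m$ span the same vector space as its coefficients.
\end{proof}

Multiplicities are additive for the product $P\otimes P'$ of operators in separate arguments. They are preserved by ramified coverings, up to the normalization of $\nu$.

The values of $P$ on units generate its ideal of coefficients. So the multiplicity of $\cP$ is at most that of this ideal. In particular, $\cP$ is elementary wherever some coefficient is nonzero.

In coordinates $z$, write
$$
P(z^{m_1},\dots,z^{m_q})=\sum_\alpha p_\alpha(m)\,z^{\alpha+m_1+\dots+m_q}
$$
with polynomials $p_\alpha$. The exponents $\alpha$ with $p_\alpha\ne0$ form the \emph{support} of $P$, and we call them its \emph{monomials}. The negative entries of each $\alpha$ have sum at least $-d$. The monomial valuation with weights $w$ gives $P$ the multiplicity $\min\langle w,\alpha\rangle$. The terms attaining the minimum form the \emph{initial part}. For a polynomial operator, the \emph{degree} and the \emph{top part} are defined in the same way with the maximum. For a family of operators, the support is the union of the supports.

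We allow formal coordinates. If the weights are positive, such coordinates can be truncated. On a surface, a formal curve of positive multiplicity lies in the zero set of the coefficients, and hence converges.

To decide whether $\cP$ is elementary at $p$, it suffices to consider valuations centered at $p$. Indeed, suppose that $\nu_D(\cP)>0$. We may assume that $D$ is smooth, and pick a point of $D$ over $p$. Give weight $1$ to the equation of $D$ and a small positive weight to the other coordinates there. The multiplicity remains positive.

\subsection{Operators on Surfaces}
\begin{Lemma}\label{lem-curve}
Let $f=\prod f_i^{r_i}$ be a function on a smooth curve or surface, and let $m\ge1$. An operator $P$ has multiplicity at least $mr_i$ along each $\{f_i=0\}$ if and only if
\begin{equation}\label{eq-div}
P(f^{n_1}g_1,\dots,f^{n_q}g_q)\in(f^{\,n_1+\dots+n_q+m})\quad\text{for all }n_i\ge0\text{ and all }g_i.
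\end{equation}
This relation is inherited by the initial parts of $P$ and $f$, and by their top parts when they are polynomial.
\end{Lemma}
\begin{proof}
Apply Lemma~\ref{lem-test}, with a test system containing $f$. For the last assertion, take homogeneous $g_i$ and compare the components of the expected degree.
\end{proof}

\begin{Lemma}\label{lem-hom}
Grade $\C[x,y]$ by $\deg x=s$ and $\deg y=1$, with $0<s\le1$. Let $f$ be homogeneous, reduced and singular at $0$. Then $\deg f\ge1+s$. If a nonzero homogeneous operator $P$ has multiplicity at least $m$ along every component of $\{f=0\}$, then $\deg P\ge m\deg f$.
\end{Lemma}
\begin{proof}
A homogeneous polynomial of degree less than $1+s$ has the form $cy+c'x^l$, so it is not both reduced and singular.

A nonzero component of the principal symbol of $P$ is a tensor $\tau$ of the same degree as $P$. Its multiplicities are at least those of $P$. The Euler field and the Hamiltonian field of $f$ form a basis of the vector fields tangent to $\{f=0\}$, since their determinant is a constant multiple of $f$ (compare \cite{Sa}). Their degrees are $0$ and $\deg f-1-s\ge0$. In this basis the coefficients of $\tau/f^m$ are regular outside the origin, and therefore polynomial.
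\end{proof}

\subsection{Admissible Triples and their Blowing-up}
Let $E$ be a divisor with normal crossings on a three-dimensional orbifold $M$. We assume that it is a union of smooth divisors $E_1,E_2,\dots$, labelled in order of creation. Suppose that $\cP$ has multiplicity at least $0$ along them.

If $Y=\{e_1=\dots=e_r=0\}$ is an intersection of components, the \emph{restriction} $\cP|Y$ is the family of operators
$$
(f_1,\dots,f_q)\longmapsto e^{-(b_1+\dots+b_q)}P(e^{b_1}f_1,\dots,e^{b_q}f_q)\big|_Y ,
$$
where $P$ runs over generators of $\cP$ and the $b_i$ over multi-indices. Its support consists of the monomials of $\cP$ whose $e$-exponents vanish. Its multiplicities do not depend on the choice of the equations $e_i$.

\begin{Definition}
The triple $(M,E,\cP)$ is \emph{admissible} if
\begin{itemize}
\item[(A)] the restriction of $\cP$ to each stratum of $E$ is nonzero;
\item[(B)] locally there is a constant $c$ such that $\nu(\cP)\le c\,\nu(e_1\cdots e_r)$ for all valuations centered at points of $E$.
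\end{itemize}
\end{Definition}

A \emph{weighted center} is a filtration by ideals which is locally defined by a monomial valuation $\nu$, in coordinates $z$ adapted to $E$. Scale the weights to coprime integers $w_i\geq0$. The blowing-up has charts
$$z_i=t^{w_i},\qquad z_j=t^{w_j}z_j'\quad(j\neq i),$$
on which the $w_i$-th roots of unity act (see \cite{ATW2}). We add $\{t=0\}$ to $E$. The restriction of the strict transform to $\{t=0\}$ depends only on the initial part of $\cP$, and its support is the projection of the support of that initial part.

Condition (B) is preserved by any such blowing-up with center in $E$. For our centers, (A) will be seen from the description of the new strata.

\section{Newton Polygon and the Local Invariant}\label{sec-inv}
\subsection{Definition}
Let $R$ be a nonzero family of operators on a smooth surface germ. A valuation \emph{of type} $s\in[0,1]$ is a monomial valuation with weights $(s,1)$ in some formal coordinates $(x,y)$. It depends only on $s$ and $y$. The multiplicity
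$$
h_y(s)=\min\{j+si : (i,j)\text{ is a monomial of }R\}
$$
is concave in $s$ and lies between $-d$ and $h_y(1)+d$. The number $h_y(1)$ does not depend on $y$. Put $k=\sup h_y(s)$, over all $y$ and $s$.

\begin{Lemma}\label{lem-contact}
Suppose $k>0$. Let $l$ be the intersection multiplicity of two smooth curves $\{y=0\}$ and $\{y'=0\}$, and suppose that $\theta=l\max(s,s')<1$. Then $h_y(s)$ and $h_{y'}(s')$ cannot both exceed $k-(1-\theta)k/2$.
\end{Lemma}
\begin{proof}
The valuations of type $1/l$ defined by $y$ and $y'$ coincide. Let $R_0$ be the corresponding initial part, of degree $\lambda\le k$. Let $(i,j)$ be its monomial with least $j$, in the coordinates $(x,y)$. Then
$$h_y(s)\le j+si=(1-ls)j+ls\lambda .$$
If the lemma fails, this gives $j>k/2$. So $R_0$ has multiplicity greater than $k/2$ along the initial form of $y$, and likewise along that of $y'$. These are two distinct curves of degree $1$. Lemma~\ref{lem-hom} gives $\lambda>k$, which is absurd.
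\end{proof}

\begin{Definition}
A family which is homogeneous of degree $k>0$ for the weights $(s,1)$, $0<s\le1$, is \emph{balanced} if, in every homogeneous coordinate system, it has a monomial with $i>0$ and, when $s<1$, a monomial with $i\le0$.
\end{Definition}

A balanced family has multiplicity less than $k$ along every homogeneous curve. For smooth curves this follows from the definition. For a singular curve the multiplicity is at most $k/2$, by Lemma~\ref{lem-hom}, because an irreducible one has degree at least $2$.

\begin{Proposition}\label{prop-opt}
If $k>0$, the supremum is attained, and there is a least type $s$ for which it is attained. The numbers $k,s$ are rational and the corresponding valuation is unique. If $s>0$, the initial part of $R$ is balanced.
\end{Proposition}
\begin{proof}
Suppose first that $h_{y_n}(s_n)\to k$ with $s_n$ decreasing to $0$. If $s_n=0$ for large $n$, the values are integers and $k$ is attained with type $0$. Otherwise, by Lemma~\ref{lem-contact}, the curves $\{y_n=0\}$ converge to a formal curve $\{y=0\}$, with contact at least $1/(2s_n)$ for large $n$. By concavity,
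$$h_y(2s_n)=h_{y_n}(2s_n)\ge k-o(1).$$
So every monomial in the coordinates $(x,y)$ has $j\geq k$, and again $k$ is attained with type $0$.

If there is no such sequence, we may restrict to types $s\ge s_0$, for some $s_0>0$. Only finitely many monomials can satisfy $j+si\le k$ for some $s\in[s_0,1]$. So there are finitely many functions $h_y$ on this interval, and existence and rationality follow.

Uniqueness follows from Lemma~\ref{lem-contact}. Finally, if all the initial monomials had $i\le0$, we could decrease $s$. If they all had $i>0$ and $s<1$, we could increase $k$.
\end{proof}

Now let $(M,E,\cP)$ be admissible and let $p$ lie on exactly $r$ components of $E$, with intersection $Y$.
\begin{itemize}
\item If $r=1$, define $k(p)$ and $s(p)$ as above, from $R=\cP|Y$.
\item If $r=2$, let $k(p)$ be the multiplicity of $\cP|Y$ at $p$, and put $s(p)=0$.
\item If $r=3$, put $k(p)=0$.
\end{itemize}
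We say that $p$ is \emph{semistable} if $k(p)\le0$. Otherwise its \emph{invariant} is $\inv(p)=(k(p),s(p))$. We set
$$
(k,s)\prec(k',s')\iff k<k',\ \text{ or }\ k=k'\text{ and }s>s',
$$
and regard semistable points as smaller than all others.

\begin{Lemma}\label{lem-dcc}
For fixed $d$, there is no infinite strictly decreasing sequence of invariants. In particular, there is $\kappa=\kappa(d)>0$ such that $k(p)<\kappa$ implies $k(p)\le0$.
\end{Lemma}
\begin{proof}
Each invariant is the greatest pair $(k,s)$ subject to $0\le s\le1$, $k\le j+si$ and $k\le j'+si'$, for two suitable monomials. For $0<s<1$, take initial monomials with $i\le0<i'$. For $s=1$ one with $i>0$ suffices, and for $s=0$ one of the form $(i,k)$ with $i\le0$.

The four integers are at least $-d$. By Dickson's lemma, any infinite sequence of such quadruples has a term that is componentwise at most a later term. The later invariant is then not smaller.
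\end{proof}

\subsection{The Set of Unstable Points}
By a \emph{curve of multiplicity $m$} we mean an irreducible curve in some $E_i$, not contained in another component, along which $\cP|E_i$ has multiplicity $m$.

\begin{Lemma}\label{lem-locus}
\emph{(a)} There are finitely many curves of positive multiplicity. With finitely many exceptions, each point which is not semistable lies on one of them and has invariant $(m,0)$, where $m$ is the multiplicity of that curve.

\emph{(b)} Let $\Gamma\subset E_i$ be a union of curves of multiplicity at least $m\ge1$, and let $p\in\Gamma$. Then $\inv(p)\succeq(m,0)$. Moreover $k(p)>m$, unless $\Gamma$ is smooth at $p$ and transverse to the other components of $E$.
\end{Lemma}
\begin{proof}
(a) The points in question lie in the zero sets of the restricted systems. On the double curves of $E$ these sets are finite, by (A).

Let $C=\{f=0\}$ be a curve of multiplicity $m$ in the zero set of $R=\cP|E_i$. The functions $f^{-\sum n_i-m}P(f^{n_1}g_1,\dots,f^{n_q}g_q)$, for $P\in R$ and units $g_i$, generate a coherent ideal which does not vanish identically on $C$. At a smooth point of $C$ where one of them is a unit, each valuation $\nu$ of type $s$ satisfies $\nu(R)\le m\nu(f)\le\max(m,0)$. This proves (a).

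(b) Let $f$ be a reduced equation of $\Gamma$. If $p$ lies on another component, restrict \eqref{eq-div} to the stratum of $p$. This excludes $r=3$. For $r=2$ it shows that $k(p)$ is at least $m$ times the intersection multiplicity of $\Gamma$ with the double curve.

Let $r=1$. If $\Gamma$ is smooth, it defines a valuation of type $0$. Suppose that it has multiplicity $n\ge2$ as a plane curve. Choose $y$ and $\sigma$ so that the valuation of type $\sigma$ takes the value $n$ on $f$, with $\sigma$ as small as possible. Since $f$ is reduced, $\sigma>0$, and the initial form of $f$ is not a power of the equation of a smooth curve. Lemmas~\ref{lem-curve} and~\ref{lem-hom} give $h_y(\sigma)\ge m(1+\sigma)>m$.
\end{proof}

\section{Local Theory}\label{sec-local}
\subsection{Deformations of Balanced Families}
Filter $\C[x,y]$ by the degree with weights $(s,1)$, where $0<s\leq1$ is rational. A \emph{compatible grading} is a grading of this algebra that induces the same filtration. It has unique homogeneous generators of the form $x+c$ and $y+\varphi(x)$, with $\deg\varphi<1$.

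\begin{Proposition}\label{prop-def}
Let $R$ be a family of polynomial operators of degree at most $k$, whose part $R_0$ of degree $k$ is balanced.
\begin{itemize}
\item[(i)] There is at most one compatible grading for which all members of $R$ are homogeneous of degree $k$.
\item[(ii)] If there is none, the invariant of $R$ at every point of $\C^2$ is $\prec(k,s)$.
\end{itemize}
\end{Proposition}
\begin{proof}
(i) Suppose that there are two, and take the first as the standard grading. The difference of the two Euler fields is a nonzero vector field of negative degree, whose Lie derivative annihilates $R=R_0$. So does each of its homogeneous components $\xi=c\,\partial_x+\varphi(x)\partial_y$. Take $\xi\neq0$.

If $c\ne0$ or $s=1$, a homogeneous change of coordinates turns $\xi$ into a multiple of $\partial_x$. All monomials then have $i\le0$, which is excluded. Otherwise $s<1$ and $\xi$ is a multiple of $x^l\partial_y$. In the coordinates $(x,y/x^l)$ the coefficients of $R$ do not depend on the second variable, so all monomials have $j\le0$. This is also excluded, since a monomial with $i\le0$ has $j\ge k$.

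(ii) Consider a point with invariant $(k',s')$, $k'\ge k$, and translate it to the origin. Let $\nu$ be the optimal valuation there.

If $s'=0$, there is an algebraic curve of multiplicity at least $k$. By Lemma~\ref{lem-curve}, $R_0$ then has multiplicity at least $k$ along a homogeneous curve, which is impossible. So $s'>0$. We claim that
\begin{equation}\label{eq-claim}
k'=k,\qquad s'\ge s,\qquad\text{and }\ \nu(x)\le s\ \text{ if }\ s'=s<1.
\end{equation}
Let $T=\sup\nu(f)/\deg f$ over nonconstant polynomials $f$.

\emph{Case 1: $T(1+s)\le1+s'$.} We have $T\ge\nu(x)/s\ge s'/s$. Hence $s'\le s$ and $T\le(1+s')/(1+s)\le1$. By Proposition~\ref{prop-app}(i), $k'\le Tk$. So $T=1$, $k'=k$, $s'=s$ and $\nu(x)\le s$.

\emph{Case 2: $T(1+s)>1+s'$.} For $m$ in the value group of $\nu$, let $\fb_m$ be the ideal spanned by the top parts of the polynomials with $\nu\ge m$. It is homogeneous and of finite codimension. By Proposition~\ref{prop-app}(ii), the algebra $\bigoplus_{m\ge0}\fb_m$ is finitely generated. Choose $N>0$ with $\fb_{nN}=\fb_N^n$ for all $n$. Let $u$ be a Rees valuation of $\fb_N$, normalized by $u(\fb_N)=N$. Then $u(\fb_m)\ge m$ for all $m$, and $u$ has a test system made of elements of $\fb_N$ of value $N$.

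Let $A$ be a polynomial operator with top part $A_0$. Then $A_0$ maps $\fb_{m_1}\times\dots\times\fb_{m_q}$ into $\fb_{m_1+\dots+m_q+\nu(A)}$. Lemma~\ref{lem-test}, applied to the test system just chosen, gives $u(A_0)\ge\nu(A)$. Therefore, in all homogeneous coordinates,
$$
u(R_0)\ge k',\qquad u(\partial_x),\,u(\partial_y)\ge-1,\qquad u(\partial_x\wedge\partial_y)\ge-1-s',\qquad u(x)\ge\nu(x).
$$

Since $\fb_N$ is homogeneous, $u$ is invariant under the action of $\C^*$. So on homogeneous polynomials it has the form $\alpha\deg+\beta\,\nu_C$, where $C$ is an irreducible homogeneous curve and $\beta\ge0$. Suppose that $\beta>0$ and $C=\{f=0\}$ is singular. Then $\alpha\ge0$, because $u(x)\geq0$. Also $\alpha+\beta\le1$, as we see by applying $\partial_y$ to $f$. Testing on monomials in $f$ and $x$ gives $u(R_0)\le\alpha k+\beta k/2<k$, a contradiction.

Hence $u$ is monomial in some homogeneous coordinates, with weights $u_x,u_y\le1$. If $s=1$, we name the coordinates so that $u_x\le u_y$. A monomial $(i,j)$ of $R_0$ has weight $u_yk+i(u_x-su_y)$. As $R_0$ is balanced and $u(R_0)\ge k'\ge k$, we obtain $u_y=1$, $k'=k$ and $u_x\ge s$. The inequality for $\partial_x\wedge\partial_y$ gives $u_x\le s'$. Thus $s'\ge s$, and if $s'=s$ then $\nu(x)\le u_x=s$. This proves \eqref{eq-claim}.

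It remains to exclude $s'=s$. If $s=1$, then $\nu$ is the order at the origin. If $s<1$, the inequality $\nu(x)\le s$ shows that $\nu$ is monomial in coordinates $(x,y+\varphi(x))$, where we may take $\deg\varphi<1$ after a homogeneous change of $y$. In both cases $\nu$ is the valuation of a compatible grading. For this grading $R$ has multiplicity $k$ and degree at most $k$. So it is homogeneous, against the hypothesis.
\end{proof}

\subsection{Families Polynomial in One Variable}
\begin{Proposition}\label{prop-poly}
Let $U\subset\C$ be a disc or $\C$. Let $R$ be a family of operators on $U\times\C$, polynomial in $y$, of degree $k\ge1$ for the weights $(0,1)$. Suppose that its top part has multiplicity at most $0$ along each line $\{x=x_0\}$.
\begin{itemize}
\item[(i)] There is at most one curve along which $R$ has multiplicity at least $k$. If it exists, it is the graph of a holomorphic function $\psi$ on $U$, and $R$ is homogeneous of degree $k$ in $y-\psi(x)$.
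\item[(ii)] At every point, all valuations of type $s\in[0,1]$ give $R$ multiplicity at most $k$.
\end{itemize}
\end{Proposition}
\begin{proof}
(i) Such curves lie in the zero set of the coefficients. So a finite union of them has a reduced equation $f=c(x)y^l+\cdots$, polynomial in $y$. By Lemma~\ref{lem-curve}, the top part of $R$ has multiplicity at least $kl$ along $\{y=0\}$, and positive multiplicity along the zeros of $c$. Hence $c$ has no zeros and $l=1$. In the variable $y-\psi$, the multiplicity and the degree are both $k$.

(ii) Translate the point to the origin. The top part has a monomial $(i,k)$ with $i\le0$, and this remains true after any change $y\mapsto y+\varphi(x)$. Let $\nu$ be of type $s$, defined by a coordinate $y'$. By continuity we may assume $s>0$. Let $l$ be the intersection multiplicity of $\{y'=0\}$ with $\{x=0\}$.

If $l=1$, the monomial $(i,k)$ gives $\nu(R)\le k+si\le k$. If $l\geq2$ and $ls\ge1$, then $\nu$ is monomial in $(x,y)$ and $\nu(R)\le i+sk\le k$.

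Suppose that $l\ge2$ and $ls<1$. Replace $y'$ by its Weierstrass polynomial $f=y^l+\cdots$. Then $\nu(f)=1$ and $\nu(y)=s$, and the initial form of $x$ is a constant times $y^l$. So the products $x^ay^rf^n$ with $0\le r<l$ have linearly independent initial forms. Expanding in these products, we see that a polynomial $g$ of degree $D$ in $y$, whose leading coefficient has order $a$ in $x$, satisfies
$$\nu(g)\le lsa+D/l .$$
Apply a member of $R$ to functions $x^{a_i}f^{n_i}$. For a suitable member and suitable exponents, the result has degree $l\sum n_i+k$, and its leading coefficient has order at most $\sum a_i$. Hence $\nu(R)\le k/l$.
\end{proof}

\subsection{Blowing-up a Smooth Point of the Divisor}
\begin{Theorem}\label{thm-point}
Suppose that $\inv(p)=(k,s)$ with $s>0$. There is a canonical weighted center supported at $p$ whose blowing-up is admissible and has invariant $\prec(k,s)$ at every point over $p$.
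\end{Theorem}
\begin{proof}
Take coordinates $(e,x,y)$ with $E=\{e=0\}$, such that $(x,y)$ define the optimal valuation on $E$. Let
$$
b=\min\Big\{\frac{n}{k-j-si}\ :\ (n,i,j)\text{ is a monomial of }\cP,\ j+si<k\Big\}>0 .
$$
For $0<\beta\le b$, the valuation $\nu_\beta$ with weights $(1,\beta s,\beta)$ gives $\cP$ the multiplicity $\beta k$. So $b$ is bounded independently of the coordinates, by (B). The denominators above take finitely many values. We can therefore choose the coordinates so that $b$ is maximal, and take $\nu_b$ as the center.

In the chart $e=t^N$, $x=t^{Nbs}x'$, $y=t^{Nb}y'$, the restriction $R$ to $\{t=0\}$ is a polynomial family of degree $k$. Its top part comes from the monomials with $n=0$, so it is balanced by Proposition~\ref{prop-opt}.

Suppose that $R$ is homogeneous for a compatible grading, with generators $x'+c$ and $y'+\sum c_lx'^l$. By Proposition~\ref{prop-def}(i), this grading is invariant under the $N$-th roots of unity. Hence
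$$x+ce^{bs},\qquad y+\sum c_l\,e^{b(1-sl)}x^l$$
involve only integral powers of $e$. They are new coordinates, with the same restriction to $E$ and a larger value of $b$. This is impossible. By Proposition~\ref{prop-def}(ii), all points of this chart over $p$ have invariant $\prec(k,s)$.

The other points over $p$ form a double curve of the new divisor. They correspond to the irreducible homogeneous curves $C$ in the plane $(x,y)$. The value of $k$ at such a point is the multiplicity along $C$ of the balanced initial part of $\cP|E$. It is less than $k$. All the restrictions are nonzero.

Finally, we prove that the center is canonical. Let $(\tilde x,\tilde y)$ be another maximal choice. The optimal valuation on $E$ is unique, so we may assume that $\tilde x\equiv x$ and $\tilde y\equiv y$ modulo $e$. Let $\beta\le b$ be the largest number with $\nu_\beta(\tilde x)\ge\beta s$ and $\nu_\beta(\tilde y)\ge\beta$. If $\beta<b$, the restriction to the exceptional divisor of $\nu_\beta$ is homogeneous for two different compatible gradings, one for each coordinate system. This contradicts Proposition~\ref{prop-def}(i). So $\beta=b$ and the two centers agree.
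\end{proof}

\subsection{Blowing-up a Curve}
\begin{Theorem}\label{thm-curve}
Suppose that the largest invariant on $E$ is $(k,0)$. Let $C\subset E_i$ be a curve of multiplicity $k$. There is a canonical weighted center supported on $C$ whose blowing-up is admissible and has all its invariants $\preceq(k,0)$. The exceptional divisor contains no curve of multiplicity $k$.
\end{Theorem}
\begin{proof}
By Lemma~\ref{lem-locus}(b), $C$ is smooth and transverse to the other components, and all its points have invariant $(k,0)$. Near $p\in C$, take convergent coordinates $(e,x,y)$ with $E_i=\{e=0\}$ and $C=\{e=y=0\}$. If another component passes through $p$, let it be $\{x=0\}$.

Let $\tau$ be the part of $\cP|E_i$ of degree $k$ in $y$. It has multiplicity at most $0$ along each line $\{x=x_0\}$. Otherwise we would have $k(p')>k$ at the corresponding point $p'$ of $C$.

Put $b=\min n/(k-j)$, over the monomials $(n,i,j)$ with $j<k$. This number is locally constant along $C$. It is bounded by (B), applied to the weights $(1,\varepsilon,b)$, and it lies in a discrete set. Choose $y$ with $b$ maximal at $p$, and consider the center with weights $(1,0,b)$.

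In the chart $e=t^N$, $y=t^{Nb}y'$, the restriction $R$ to $\{t=0\}$ satisfies the hypotheses of Proposition~\ref{prop-poly}, its top part having the same support as $\tau$. Suppose that $R$ has a curve $y'=\psi(x)$ of multiplicity $k$. Then $\psi\neq0$, by the definition of $b$. The curve is unique, hence invariant under the roots of unity, so $b$ is an integer. Replacing $y$ by $y-e^b\psi(x)$ then increases $b$, a contradiction. So $R$ has no such curve.

This property determines the center at each point of $C$. Indeed, let $\tilde y$ be a second coordinate with the same property, and with $\tilde b\geq b$. Up to a unit, $\tilde y=y-e^n\chi(x,e)$ with $n\ge1$ and $\chi(x,0)\not\equiv0$, unless $\tilde y=y$. If $n<b$, the restriction for the weights $(1,0,n)$ has two curves of multiplicity $k$, contrary to Proposition~\ref{prop-poly}(i). So $y$ and $\tilde y$ define the same center with weights $(1,0,b)$. If $\tilde b>b$, then $\tilde y$ gives a curve of multiplicity $k$ for $R$. So $\tilde b=b$. The local centers therefore glue, and the result is canonical.

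By Proposition~\ref{prop-poly}, the points of the chart which lie on one component only have invariant $\prec(k,0)$. If $\{x=0\}$ is a component of $E$, the restriction to $\{t=x=0\}$ has degree exactly $k$, so its multiplicity at each point is at most $k$. The remaining points lie on the intersection of the exceptional divisor with the strict transform of $E_i$. There the restriction is given by $\tau$, so they are semistable. All the restrictions are nonzero.
\end{proof}

\subsection{Blowing-up an Isolated Corner}\label{sub-corner}
Let $p\in E_1\cap E_2$ have invariant $(k,0)$, and suppose that it lies on no curve of multiplicity at least $k$. In coordinates $(e_1,e_2,y)$, the system has the monomial $(0,0,k)$ and no monomial $(0,0,j)$ with $j<k$. Define
$$
\Delta(y)=\mathrm{conv}\Big\{\frac{(n_1,n_2)}{k-j}\ :\ (n_1,n_2,j)\text{ is a monomial},\ j<k\Big\}+\R_{\ge0}^2 .
$$
This polygon does not contain the origin. It meets both axes for every formal $y$, since otherwise $\{y=0\}$ would cut a curve of multiplicity at least $k$ on $E_1$ or $E_2$.

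For a vertex $v$, let $\cP_v$ be the part of $\cP$ supported on the monomials $((k-j)v,j)$, $j\leq k$. Call $v$ \emph{solvable} if $\cP_v$ has multiplicity $k$ along a hypersurface $y=ce^v$ over the torus $e_1e_2\neq0$. Comparison of degrees in $y$, as in Proposition~\ref{prop-poly}(i), shows that there is at most one such hypersurface and that it is a graph. So $c\ne0$ and $v$ is integral.

The substitution $y\mapsto y+ce^v$ changes a monomial $(n,j)$ into monomials $(n+lv,j-l)$ with $l\ge0$. More generally, $\Delta(y-\chi(e))$ is contained in the convex hull of $\Delta(y)$ and the Newton polygon of $\chi$. In particular, a solvable vertex is removed by replacing $y$ with $y-ce^v$, and the polygon shrinks. Remove solvable vertices in order of increasing $v_1+v_2$. In the limit we get a formal $y$ with no solvable vertex, which we call \emph{prepared}. Since $\Delta(y)$ meets both axes, we may truncate $y$.

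Let $y$ be prepared and let $\tilde y=y-\chi(e)$. The Newton polygon of $\chi$ lies in $\Delta(\tilde y)$. Otherwise the convex hull of the two would have a vertex $v\notin\Delta(\tilde y)$, and $v$ would be a solvable vertex of $\Delta(y)$. It follows that $\Delta(y)\subset\Delta(\tilde y)$. So all prepared coordinates give the same polygon $\Delta(p)$. They also give the same valuation with weights $(a_1,a_2,1)$, whenever $a_1v_1+a_2v_2\geq1$ on $\Delta(p)$.

\begin{Theorem}\label{thm-corner}
There is a canonical weighted center supported at $p$ whose blowing-up is admissible and has the following property. All points over $p$ have invariant $\prec(k,0)$, with at most one exception $p'$. This point is again a corner of invariant $(k,0)$ lying on no curve of multiplicity at least $k$, and $\Delta(p')$ has fewer vertices than $\Delta(p)$.
\end{Theorem}
\begin{proof}
Let $E_1$ be the older component. List the vertices as $v^0,\dots,v^m$, starting on the axis $v_2=0$. Let $a\cdot v=1$ be the line through $v^0$ and $v^1$. Take the center with weights $(a_1,a_2,1)$, and let $(A_1,A_2,B)$ be the proportional coprime integers.

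In the chart $e_1=t^{A_1}$, $e_2=t^{A_2}x$, $y=t^By'$, the restriction $R$ is polynomial of degree $k$ in $y'$. Its top part comes from the monomial $(0,0,k)$, so Proposition~\ref{prop-poly} applies with $U=\C$. The further restriction to $\{x=0\}$ is given by $\cP_{v^0}$. As $v^0$ is not solvable, it has multiplicity less than $k$ at each point. Hence $R$ has no graph of multiplicity $k$, and all invariants in this chart are $\prec(k,0)$.

Next consider the line $\{t=x=0\}$ in the chart $e_1=t^{A_1}x$, $e_2=t^{A_2}$, $y=t^By'$. If $m=1$, the restriction to it is given by $\cP_{v^1}$, and has multiplicity less than $k$ everywhere. If $m>1$, it is homogeneous of degree $k$ in $y'$. Then only the origin $p'$ fails to be semistable.

The polygon $\Delta(y')$ at $p'$ is obtained from $\Delta(p)$ by the map $v\mapsto(v_1,B(a\cdot v-1))$. Its vertices are the images of $v^1,\dots,v^m$. They are not solvable, because solvability is unaffected by monomial changes of coordinates. So $y'$ is prepared. The polygon meets both axes, so $p'$ lies on no curve of multiplicity at least $k$.

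The only remaining point over $p$ is a triple point. The restriction to it is nonzero because of the monomial $(0,0,k)$.
\end{proof}

\section{Global Theory}\label{sec-global}
\subsection{Reduction to Semistable Points}
\begin{Theorem}\label{thm-ss}
An admissible triple can be transformed, by finitely many blowing-ups of the three kinds above, into an admissible triple in which every point of the divisor is semistable. The largest invariant never increases along the sequence. The centers depend only on the triple and its labels.
\end{Theorem}
\begin{proof}
By Lemma~\ref{lem-locus}(a), there are finitely many values of the invariant. Let $(k,s)$ be the largest. By Lemma~\ref{lem-dcc}, it suffices to make it decrease.

If $s>0$, it is attained at finitely many points, and we apply Theorem~\ref{thm-point} to all of them.

If $s=0$, the curves of multiplicity $k$ in each $E_i$ are smooth and disjoint, by Lemma~\ref{lem-locus}(b). We blow them up by Theorem~\ref{thm-curve}, first those in $E_1$, then those in $E_2$, and so on. Each blown-up curve is replaced by a double curve of the divisor, and no new curve of multiplicity $k$ appears. So eventually there are none. The points with invariant $(k,0)$ are then finitely many corners. They disappear after repeated use of Theorem~\ref{thm-corner}.
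\end{proof}

\subsection{Semistable Points are Elementary}
\begin{Theorem}\label{thm-lc}
Let $(M,E,\cP)$ be admissible, and suppose that every point of $E$ is semistable. Then $\cP$ is elementary at every point of $E$.
\end{Theorem}
\begin{proof}
At a triple point, (A) says that $e^{-\sum b_i}P(e^{b_1},\dots,e^{b_q})$ is a unit for some $P$ and some $b_i$. We conclude by Lemma~\ref{lem-test}.

Let $p\in E$ be any other point, and let $\nu$ be a valuation centered at $p$. Its divisor is reached by blowing up its successive centers \cite[Lemma~2.45]{KM}. So it is a Rees valuation of an ideal $\fa$ whose zero set is $\{p\}$. We work near $p$ and its preimages.

For a positive rational $c=N'/N$, let $\cP_c=\cP^{\otimes N}\otimes\fa^{N'}$. This is an admissible system. Let $k_c$ be its invariant $k$, divided by $N$. Thus $k_c$ is the supremum of $u(\cP)+c\,u(\fa)$ over the valuations $u$ of the stratum that were used to define $k$. We keep the same letters for strict transforms.

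Suppose that $k_c<\kappa(d)$ everywhere, where $\kappa(d)$ is the constant of Lemma~\ref{lem-dcc} for the order of $\cP$. This holds at the start if $c$ is small. Apply Theorem~\ref{thm-ss} to $\cP_c$. At every stage, the invariant $k$ of $\cP$ is at most $k_c<\kappa(d)$. \emph{So every point remains semistable for $\cP$.} Each center is a monomial valuation whose weights on a stratum are proportional to those of one of the valuations $u$. Its multiplicity for $\cP$ is at most the corresponding multiplicity of the restriction. Hence it is at most $0$.

At the end of this sequence $k_c\le0$. Since $u(\cP)\ge-d$, we get $u(\fa)\le d/c$ for every $u$. Therefore $k_{c'}<\kappa(d)$ for all rational $c'$ with $c<c'<c\,(1+\kappa(d)/d)$, and we can repeat the argument with $c'$ in place of $c$.

After finitely many repetitions we have $k_c\leq0$ with $c>d$. Then $u(\fa)<1$ for every $u$, so the strict transform of $\fa$ is the unit ideal. Thus $\fa$ has become principal, and $\nu$ is given by a component of the final divisor. Along this component the strict transform of $\cP$ has multiplicity $0$. Each blowing-up had nonpositive multiplicity for $\cP$, so the pull-back of $\cP$ is its strict transform divided by a monomial. Hence $\nu(\cP)\le0$.
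\end{proof}

\subsection{Proof of the Main Theorem}
Let $Z\subset M$ be a nowhere dense closed analytic set, with ideal $I_Z$. Assume that, locally on $M$,
\begin{equation}\label{eq-bound}
\nu(\cP)\le c\,\nu(I_Z)\quad\text{for a constant $c$ and all valuations $\nu$ centered at points.}
\end{equation}
In particular, $\cP$ is elementary outside $Z$.

Apply canonical principalization \cite{BM} to $I_Z$. The preimage of $Z$ becomes a labelled divisor $E$ with normal crossings, and the strict transform of $\cP$ satisfies (B).

To obtain (A), write $\cP$ in a logarithmic frame and take the smallest monomial ideal containing its coefficients. This is a coherent ideal, and its formation commutes with blowing-ups of strata \cite[\S3]{ATW1}. Make it principal by such blowing-ups. For the strict transform it becomes the unit ideal, which is condition (A).

Theorems~\ref{thm-ss} and~\ref{thm-lc} now give a sequence of blowing-ups $\pi$, with centers over $Z$, such that the strict transform $\cP'$ is elementary everywhere.

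We use this construction twice. First let $Z$ be the zero set of the coefficients of $\cP$. Then \eqref{eq-bound} holds by the Nullstellensatz. We obtain $\pi^*\cP=g\cP'$, where $g$ is locally a monomial with integral exponents in the equations of the divisor. Let $D^+$ be the union of the components with positive exponent. Every valuation satisfies $\nu(\cP)\le\nu(g)$. Therefore
$$\NElem(\cP)=\pi(D^+).$$
This set is analytic by the proper mapping theorem, and it is nowhere dense. The same inequality shows that \eqref{eq-bound} holds with $Z=\NElem(\cP)$.

We now start again with $Z=\NElem(\cP)$. This gives (i), (ii) and (iii). All centers are canonical. So they are invariant under the groups of the orbifold charts, and under conjugation in the real case. \qed

\appendix
\section{A Slope Inequality}\label{app}
Let $\deg$ be the degree on $\C[x,y]$ with rational weights $(s,1)$, $0<s\leq1$. Let $\nu$ be a valuation of rational type $s'\in(0,1]$ at the origin. Let $T=\sup\nu(f)/\deg f$, over nonconstant polynomials. It is finite, since $\nu(f)\le\deg f/s$.

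We use three known results.
\begin{enumerate}
\item On a normal $\mathbb Q$-factorial projective variety, the maximal slope with respect to a movable class is additive under reflexive tensor products \cite[Theorem~4.2]{GKP}.
\item A smooth projective rational surface with big anticanonical class has a finitely generated Cox ring \cite{TVV}.
\item A locally nilpotent derivation of $\C[x,y]$ has the form $g\,\xi_h$, where $g$ and $h$ are polynomials and $\xi_h$ is the Hamiltonian field of $h$ \cite{R}.
\end{enumerate}

\begin{Proposition}\label{prop-app}
\emph{(i)} If $T(1+s)\le1+s'$, then $\nu(P)\le T\deg P$ for every nonzero polynomial operator $P$.

\emph{(ii)} If $T(1+s)>1+s'$, the bigraded algebra
$$\bigoplus_{n,m\ge0}\{f:\deg f\le n,\ \nu(f)\ge m\},$$
indexed by the two value groups, is finitely generated.
\end{Proposition}
\begin{proof}
Compactify $\C^2$ to the weighted projective plane whose line at infinity $L$ satisfies $\nu_L=-w\deg$. Perform the weighted blowing-up of the origin whose exceptional curve $G$ satisfies $\nu_G=w'\nu$. Here $w$ and $w'$ are the denominators of $s$ and $s'$. We obtain a projective rational surface $S$ with quotient singularities, whose space of divisor classes has the basis $L,G$.

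Let $\cE=T_S(-\log(L+G))$. The section $\partial_x\wedge\partial_y$ shows that
\begin{equation}\label{eq-det}
\det\cE=-(K_S+L+G)\sim w(1+s)L-w'(1+s')G .
\end{equation}

(i) Define a curve class $\alpha$ by $L\cdot\alpha=T/w$ and $G\cdot\alpha=1/w'$. The strict transform of a curve $\{f=0\}$ has degree $T\deg f-\nu(f)\ge0$ on $\alpha$. So $\alpha$ is movable.

A nonzero polynomial tensor $\tau$ with $N$ indices is a rational section of the $N$-th reflexive tensor power of $\cE$. It spans a saturated subsheaf of rank one, whose degree is at least $\nu(\tau)-T\deg\tau$. Equality holds if the coefficients of $\tau$ have no common factor.

We claim that $\cE$ has no subsheaf of positive slope. By \eqref{eq-det}, its own degree is $T(1+s)-(1+s')\le0$. A subsheaf of rank one and positive degree would give a polynomial vector field $\xi$ with $\nu(\xi)>T\deg\xi$. Each application of $\xi$ increases $\nu-T\deg$ by at least a fixed positive amount, and this quantity is nonpositive on nonzero polynomials. So $\xi$ is locally nilpotent. By (3), $\xi=g\,\xi_h$, and we may assume $h(0)=0$. The initial part and the top part of $h$ are nonconstant. Hence
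$$\nu(\xi_h)=\nu(h)-1-s',\qquad\deg\xi_h=\deg h-1-s,$$
and
$$
\nu(\xi)-T\deg\xi=\big(\nu(gh)-T\deg(gh)\big)+T(1+s)-(1+s')\le0 .
$$
This contradiction proves the claim.

By (1), no reflexive tensor power of $\cE$ has a subsheaf of positive slope. So $\nu(\tau)\le T\deg\tau$ for every nonzero polynomial tensor $\tau$. Take for $\tau$ a nonzero component of the principal symbol of $P$. Then $\nu(P)\le\nu(\tau)\le T\deg\tau\le T\deg P$.

(ii) There is a polynomial $f$ with $\nu(f)/\deg f>(1+s')/(1+s)$. So the class \eqref{eq-det} is the sum of an effective class and a positive multiple of the big class $L$. Hence $-K_S$ is big, and so is the anticanonical class of the minimal resolution of $S$. By (2), that surface has a finitely generated Cox ring. The algebra in the statement is its ring of sections of the nonnegative integral combinations of the pull-backs of $L$ and $-G$. It is therefore finitely generated.
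\end{proof}

\section{Comments on Higher Dimensions}
The proof uses in an essential way that the strata of the divisor have dimension at most two. Consider the first term $Q^3J\otimes J$ of the example in the introduction, as an operator in three variables. Every monomial valuation at the origin gives it nonpositive multiplicity, because $3\nu(Q)$ is at most twice the sum of the weights. Yet it has multiplicity $1$ along the cone $\{Q=0\}$. So the invariant $k$ is not upper semicontinuous in three variables, and the analog of Lemma~\ref{lem-locus}(b) fails.

Two questions remain open here. We do not know whether the Main Theorem holds in dimension greater than three for linear operators, that is, for $q=1$. Nor do we know whether it holds there for all systems if the centers are allowed to leave the preimage of the nonelementary set.

\begin{thebibliography}{ABTW}
\bibitem[ABTW]{ABTW} D.~Abramovich, A.~Belotto da Silva, M.~Temkin, J.~W\l odarczyk, \emph{Principalization on logarithmically foliated orbifolds}, preprint, 2025.
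\bibitem[ATW1]{ATW1} D.~Abramovich, M.~Temkin, J.~W\l odarczyk, \emph{Principalization of ideals on toroidal orbifolds}, J. Eur. Math. Soc. 22 (2020).
\bibitem[ATW2]{ATW2} D.~Abramovich, M.~Temkin, J.~W\l odarczyk, \emph{Functorial embedded resolution via weighted blowings up}, Algebra Number Theory 18 (2024).
\bibitem[BM]{BM} E.~Bierstone, P.~Milman, \emph{Canonical desingularization in characteristic zero by blowing up the maximum strata of a local invariant}, Invent. Math. 128 (1997).
\bibitem[BS]{BS} A.~Belotto da Silva, C.~Spicer, \emph{On log canonical locally free foliations: local characterisation and relative resolution}, arXiv:2612.13506.
\bibitem[C]{C} F.~Cano, \emph{Reduction of the singularities of codimension one singular foliations in dimension three}, Ann. of Math. 160 (2004).
\bibitem[CRS]{CRS} F.~Cano, C.~Roche, M.~Spivakovsky, \emph{Reduction of singularities of three-dimensional line foliations}, arXiv:1009.1348.
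\bibitem[GHX]{GHX} B.~Guo, L.~Hou, S.-Y.~Xie, \emph{Entire curves on surfaces of log general type}, arXiv:2612.24584.
\bibitem[GKP]{GKP} D.~Greb, S.~Kebekus, T.~Peternell, \emph{Movable curves and semistable sheaves}, Int. Math. Res. Not. (2016), arXiv:1408.4308.
\bibitem[H]{H} H.~Hironaka, \emph{Characteristic polyhedra of singularities}, J. Math. Kyoto Univ. 7 (1967).
\bibitem[K]{K} G.~Kempf, \emph{Instability in invariant theory}, Ann. of Math. 108 (1978).
\bibitem[KM]{KM} J.~Koll\'ar, S.~Mori, \emph{Birational Geometry of Algebraic Varieties}, Cambridge University Press, 1998.
\bibitem[LMPZ]{LMPZ} S.~Lapointe, M.~Matviichuk, B.~Pym, B.~Zupancic, \emph{Weighted blowups and 3d Poisson desingularizations}, arXiv:2604.16698.
\bibitem[Mc]{Mc} M.~McQuillan, \emph{Very functorial, very fast, and very easy resolution of singularities}, Geom. Funct. Anal. 30 (2020).
\bibitem[MP]{MP} M.~McQuillan, D.~Panazzolo, \emph{Almost \'etale resolution of foliations}, J. Differential Geom. 95 (2013).
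\bibitem[P]{P} D.~Panazzolo, \emph{Resolution of singularities of real-analytic vector fields in dimension three}, Acta Math. 197 (2006), 167--289.
\bibitem[R]{R} R.~Rentschler, \emph{Op\'erations du groupe additif sur le plan affine}, C. R. Acad. Sci. Paris 267 (1968).
\bibitem[Sa]{Sa} K.~Saito, \emph{Theory of logarithmic differential forms and logarithmic vector fields}, J. Fac. Sci. Univ. Tokyo 27 (1980).
\bibitem[Se]{Se} A.~Seidenberg, \emph{Reduction of singularities of the differential equation $A\,dy=B\,dx$}, Amer. J. Math. 90 (1968).
\bibitem[TVV]{TVV} D.~Testa, A.~V\'arilly-Alvarado, M.~Velasco, \emph{Big rational surfaces}, Math. Ann. 351 (2011).
\end{thebibliography}
\end{document}
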